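# Transformerless network synthesis is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a given rational matrix is the admittance matrix of a finite network of resistors, inductors and capacitors. This holds for a fixed number of ports, with or without a common ground. It is also undecidable whether a matrix is a limit of such admittance matrices. In particular, the Bott–Duffin criterion has no effective multiport analogue, and the image of the Baez–Fong black box functor on RLC circuits is not recursive. In contrast, we prove that synthesis to a prescribed tolerance can be carried out algorithmically.

## 1. Introduction

Fong's thesis [8, Ch. 6] and Baez–Fong [2] construct the black box functor, which sends a circuit to its behaviour at the terminals. The thesis names the converse problem, *synthesis*, as one of the two basic questions about systems [8, §5.1]. It shows that the behaviours of resistor circuits are exactly the Dirichlet forms. For circuits of resistors, inductors and capacitors it obtains only a necessary condition. Determining which behaviours occur is the classical problem of transformerless multiport synthesis.

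An *RLC network* is a finite graph in which each edge $e$ has an admittance $y_e(s)$ equal to a positive real multiple of $1$, $1/s$ or $s$. A *grounded $n$-port* is such a network with distinct terminals $0,1,\dots,n$, in which every node is connected to some terminal. Its $n\times n$ admittance matrix maps the voltages at $1,\dots,n$, measured from $0$, to the currents entering there.

A matrix $W(s)$ is **realizable** if it is the admittance matrix of a grounded $n$-port. It is **approximable** if it is a pointwise limit, for real $s>0$, of realizable matrices. Neither the size of the networks nor the element values are bounded.

### Previous results

* For $n=1$, the realizable functions are exactly the rational positive-real functions (Brune [5], Bott–Duffin [3]).
* If ideal transformers are allowed, every symmetric rational positive-real matrix is realizable. See [1] and the survey [10].
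* Without transformers there are further necessary conditions on the positive real axis, such as Cederbaum's paramountcy [6]. For grounded ports, the off-diagonal entries must be nonpositive and the row sums nonnegative. Fialkow and Gerst [7] characterized single voltage transfer functions.
* Milton and Seppecher [13] solved the multiport problem at one fixed frequency.
* Guevara Vasquez, Milton and Onofrei [9] solved the all-frequency problem for spring–mass networks in two and three dimensions. They note that for electrical networks they know such results only for two terminals.

To my knowledge, the transformerless multiport problem has remained open, with neither a decision procedure nor a proof that none exists.

### New results

**Theorem 1.** Let $A,B\subset\mathbb N$ be disjoint recursively enumerable sets. There are an integer $n$ and an $n\times n$ matrix $W(s,t)$ over $\mathbb Q(s)[t]$, of degree at most 2 in $t$, such that the matrices $W_\nu(s)=W(s,2^{-\nu})$ have the following properties.

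1. $W_\nu$ is realizable if and only if $\nu\in A$.
2. $W_\nu$ is approximable if and only if $\nu\notin B$.
3. Every $W_\nu$ is symmetric, lossless and positive-real. For $s>0$ it has negative off-diagonal entries and positive row sums.

The networks in the positive cases need only inductors and capacitors.

A *general $p$-port* is an RLC network with any $p$ ordered pairs of nodes as its ports, the two nodes of each pair lying in one component. Different ports may or may not share nodes. We describe it by its impedance matrix, and define realizability and approximability accordingly.

**Theorem 2.** Statements 1 and 2 of Theorem 1 also hold for general $p$-ports, for a fixed $p$ and a computable sequence of nonsingular impedance matrices over $\mathbb Q(s)$.

The next theorem shows that the difficulty disappears once a tolerance is fixed.

**Theorem 3.** There is an absolute constant $c$ with the following property. Let $S\subset[1/\kappa,\kappa]$ be finite and nonempty, let $D=n|S|$, and let $0<\varepsilon<1$. Every grounded $n$-port, with admittance $Y$, can be replaced by one that uses the same kinds of elements, has at most $(2\kappa D/\varepsilon)^{cD}$ nodes, and has admittance $Y'$ satisfying
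$$|Y'_{ij}(s)-Y_{ij}(s)|\le\varepsilon\operatorname{tr}Y(1)\qquad(s\in S).$$

**Corollary 4.** There is a fixed $n$ such that, for $n\times n$ matrices over $\mathbb Q(s)$:

* (a) Realizability is $\Sigma^0_1$-complete and approximability is $\Pi^0_1$-complete.
* (b) No algorithm that always halts accepts all realizable matrices and rejects all non-approximable ones.
* (c) No computable function of a realizable matrix bounds the size of its smallest realization.
* (d) In a certain real vector space of such matrices, of dimension at most 3, no semialgebraic set contains all the realizable matrices and only approximable ones. The same holds for sets definable in any o-minimal expansion of the real field.

Nevertheless, for every $n$, the distance from a given matrix to the realizable ones on a finite set of positive rational frequencies is computable to any precision.

### Method

We encode a computation as a probability measure on a union of polytopes with three equal marginals. Such a measure yields a network whose admittance does not depend on the length of the computation. The main work is the converse: any sequence of networks with that limiting admittance, whatever their topology, produces such a measure.

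We use three classical theorems.

* Counter machines compute all partial recursive functions [14].
* The first-order theory of the real field is decidable [16].
* A Lipschitz map from a subset of a Euclidean space to a Euclidean space extends to the whole space with the same constant (Kirszbraun [11]).

Simulating machines by piecewise affine maps is standard; see [12]. The link between monotone maps and Kirszbraun's theorem is due to Minty [15]. Monotone maps serve as dual certificates for cable webs in [4].

## 2. Energy

For real functions $f,g$ on the node set $V$, put
$$E_s(f,g)=\sum_{e=vw}y_e(s)\,(f(v)-f(w))(g(v)-g(w)).$$
Thus $E_s=sC+G+s^{-1}K$, where $C,G,K$ are the capacitive, resistive and inductive forms. For any form we write $E(f)=E(f,f)$.

We say that $f$ has *boundary values* $b\in\mathbb R^n$ if $f(0)=0$ and $f(i)=b_i$. For $s>0$, let $h(s)b$ minimize $E_s$ among such functions, and put $h_i(s)=h(s)e_i$. The admittance matrix $Y$ satisfies
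$$E_s(h(s)b,g)=b'\cdot Y(s)b\quad\text{whenever $g$ has boundary values }b'.\tag{1}$$

We use the maximum principle and the following facts, each of which holds edge by edge.

* $E(f^+)+E(f^-)\le E(f)$.
* $E(\varphi(f_1,\dots,f_m))\le\operatorname{Lip}(\varphi)^2\sum_jE(f_j)$.
* $E_s\le\max(s/s',s'/s)\,E_{s'}$.

Resistors do not help in approximating a lossless matrix.

**Lemma 5.** Suppose the admittances $Y_k$ of grounded $n$-ports converge on $(0,\infty)$ to a rational matrix $W$ with $W(-s)=-W(s)$. Replace each resistor of conductance $g$ by a capacitor of capacitance $g$. Then the new admittances also converge to $W$.

*Proof.* Fix $b$ and $s>0$. We first show that $G(h(s)b)\to0$.

Write $y=b\cdot Wb=P/Q$ in lowest terms. Since $y$ is odd,
$$\frac{y(s')+y(s'')}{s'+s''}=\frac{R(s',s'')}{Q(s')Q(s'')}$$
for a polynomial $R$, say of degree less than $m$. Choose distinct positive numbers $s_0=s,s_1,\dots,s_m$, and put $\alpha_j=Q(s_j)/\prod_{l\ne j}(s_j-s_l)\neq0$. An $m$-th divided difference kills $R$, so
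$$\sum_{j,l}\alpha_j\alpha_l\,\frac{y(s_j)+y(s_l)}{s_j+s_l}=0.$$
Put $f_j=h(s_j)b$. By (1), the corresponding sum for $b\cdot Y_kb$ equals
$$C\Big(\sum_j\alpha_jf_j\Big)+K\Big(\sum_j\frac{\alpha_jf_j}{s_j}\Big)+2\sum_{j,l}\frac{\alpha_j\alpha_l\,G(f_j,f_l)}{s_j+s_l}.$$
The Cauchy matrix $(1/(s_j+s_l))$ is positive definite. So this expression, which tends to $0$, is at least a fixed positive multiple of $G(f_0)$.

The new energy is $E'_s=E_s+(s-1)G\ge sG$. Let $f'$ be its minimizer with boundary values $b$. Then
$$E'_s(f_0-f')=E'_s(f_0,f_0-f')=(s-1)G(f_0,f_0-f').$$
By Cauchy–Schwarz, $E'_s(f_0-f')\le(s-1)^2G(f_0)/s\to0$. Hence
$$E'_s(f')=E_s(f_0)+(s-1)G(f_0)-E'_s(f_0-f')\to y(s).\qquad∎$$

If an RC network has admittance $Y(s)$, then replacing each conductance $g$ by an inductor of admittance $g/s$ gives an LC network with admittance $Y(s^2)/s$. This is a bijection between RC and LC networks. We work with RC networks in Sections 4 and 5.

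## 3. Computations as measures with equal marginals

Fix a counter machine that accepts the inputs in $A$, rejects those in $B$, and otherwise runs forever. After adding a step counter, we may assume that it never repeats a configuration before halting.

Encode a configuration as a point of $[0,1]^d$. The first coordinate is a rational label for the control state, and a counter with value $c$ is stored as $2^{-c}$. Incrementing halves a coordinate. The instruction "test for zero, otherwise decrement" has two branches: the coordinate equals $1$, or it lies in $[0,\frac12]$ and is doubled.

One step of the machine is therefore a partial map $F$ of $[0,1]^d$. Its domain is a finite disjoint union of closed rational boxes, and it is rational affine on each box. Let $F$ be the identity in the accepting state and undefined in the rejecting state.

For $t\in[0,1]$, let $x^t$ be the point with the initial control state, first counter coordinate $t$, and all other counter coordinates $1$. Input $\nu$ corresponds to $t=2^{-\nu}$. Put
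$$R_t=\{(x,F(x),x^t),\ (x,x^t,F(x)):x\in\operatorname{dom}F\}.$$

The set $R_t+\{-2,0,2\}^{3d}\subset[-3,3]^{3d}$ is a finite union of polytopes. Index them, with repetitions, as $P_\gamma$ for $\gamma\in\{\pm1\}^{r/3}$, where $r$ is a positive multiple of 3. Each $P_\gamma$ is defined by finitely many inequalities $g(X)\ge0$, with $g$ rational affine in $(X,t)$.

Let $\pi:\{\pm1\}^r\to\{\pm1\}^{r/3}$ multiply the signs in consecutive blocks of three. Put
$$\Omega_t=\{(\omega,X_1,X_2,X_3):\omega\in\{\pm1\}^r,\ (X_1,X_2,X_3)\in P_{\pi(\omega)}\}.$$

Call a probability measure on $\Omega_t$ or $R_t$ **balanced** if $X_1,X_2,X_3$ have the same law. Call a probability measure on $\Omega_t$ **standard** if

* the constant $1$ and the coordinates of $\omega,X_1,X_2,X_3$ are orthonormal, and
* $\mathbb E[\omega\mid X_j]=0$ and $\mathbb E[X_l\mid X_j]=0$ for all $l\ne j$.

**Lemma 6.** Let $t=2^{-\nu}$.

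1. If $\Omega_t$ carries a balanced measure, then $\nu\notin B$. If it carries a finitely supported one, then $\nu\in A$.
2. $\Omega_t$ always carries a standard measure.
3. If $\nu\notin B$, then $\Omega_t$ carries a purely atomic measure that is both balanced and standard. If $\nu\in A$, this measure can be taken finitely supported.

*Proof.* (1) Reducing all coordinates of the $X_j$ modulo 2 gives a balanced measure on $R_t$. Its common marginal $\mu$ is concentrated on $\operatorname{dom}F$. Adding the second and third marginals gives
$$2\mu=\delta_{x^t}+F_*\mu.\tag{2}$$
By induction, every configuration of the run is an atom of $\mu$, and so lies in $\operatorname{dom}F$. Thus the machine does not reject. If $\mu$ has finite support, the run is finite, so the machine accepts.

(2) Start from any probability measure on $R_t$, for example a point mass. Independently add to each of the $3d$ coordinates $x\in[0,1]$ an offset $2$, $0$ or $-2$, with respective probabilities
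$$\frac{(1-x)^2}{8},\qquad\frac{3-x^2}{4},\qquad\frac{(1+x)^2}{8}.$$
Given the original triple, the new coordinates are independent, with mean $0$ and variance $1$.

Next choose the first $\gamma$ for which $P_\gamma$ contains the new triple, and choose $\omega$ uniformly in $\pi^{-1}(\gamma)$. Given everything chosen before, the signs are pairwise independent with mean $0$. The resulting measure is standard.

(3) If $\nu\notin B$, then $\mu=\sum_{j\ge0}2^{-j-1}\delta_{F^j(x^t)}$ solves (2). It has finite support if $\nu\in A$. Draw $x$ from $\mu$ and follow it by $F(x)$ and $x^t$ in uniformly random order. This gives a balanced measure on $R_t$. The randomization in part 2 preserves balance. ∎

## 4. The matrix and its realizations

### The matrix $T$

Let $H=H_0\oplus H_1\oplus H_2\oplus H_3$, where $H_0=\mathbb R^{1+r+3d}$ and $H_j=\mathbb R^{1+d}$ for $j=1,2,3$. We call the indices $0,1,2,3$ *types*. Define
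$$\Pi_0=\{1\}\times\Omega_t\ \subset\ Q_0=\{1\}\times[-1,1]^r\times[-3,3]^{3d}\ \subset\ H_0,$$
$$\Pi_j=Q_j=\{1\}\times[-3,3]^d\subset H_j.$$
Let $\Pi=\bigcup_\tau\Pi_\tau$, and let $\mathcal K=[0,\infty)\Pi$ be the closed cone over $\Pi$. We identify a vector $f\in H$ with the function $z\mapsto f\cdot z$. In particular, affine functions on $Q_\tau$ are vectors of $H_\tau$.

Let $a_\tau$ be the first basis vector of $H_\tau$. Let $\xi_{jq}\in H_0$ be the basis vector for the $q$-th coordinate of $X_j$. Let $\zeta_{j1},\dots,\zeta_{jd}$ be the remaining basis vectors of $H_j$. Let $N$ be the adjacency matrix of the graph on the basis of $H$ with edges
$$a_\tau a_\sigma\ (\tau\ne\sigma),\qquad\xi_{jq}\zeta_{jq},\qquad\zeta_{jq}\zeta_{lq}\ (j\ne l).$$
Writing $(1,X)_j$ for a point of $H_j$, we have
$$\begin{aligned}N(1,\omega,X_1,X_2,X_3)&=(1,X_1)_1+(1,X_2)_2+(1,X_3)_3,\\ N(1,X)_1&=(1,0,X,0,0)+(1,X)_2+(1,X)_3,\end{aligned}\tag{3}$$
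and similarly for types 2 and 3.

The eigenvalues of $N$ are $3$ (which is simple), $-1$, $0$, $1\pm\sqrt2$ and $(-1\pm\sqrt5)/2$. Put $T=4I-N$. This matrix is positive definite.

### The terminals

For each type, list the affine functions $3\pm x$, where $x$ runs over its $X$-coordinates. For type 0, also list the functions $1\pm\omega_l$ and
$$g(X)+M(r-\omega'\cdot\omega).$$
Here $\omega'$ runs over $\{\pm1\}^r$, and $g$ runs over the inequalities defining $P_{\pi(\omega')}$. The integer $M$ exceeds every $|g|$ on $[-3,3]^{3d}$, for all $t\in[0,1]$.

Multiply all these functions by one small positive rational, independent of $t$, so that those of type $\tau$ have sum less than $\frac12$ on $Q_\tau$. For each type, add the function $\frac12-(\text{that sum})$. Finally, list every function twice.

This gives vectors $\ell_1,\dots,\ell_n\in H$, each rational affine in $t$. Write $\tau(i)$ for the type of $\ell_i$. They have three properties.

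* **(L1)** The vectors of type $\tau$ span $H_\tau$ and sum to $a_\tau$. Each index $i$ has a twin $i'\ne i$ with $\ell_{i'}=\ell_i$.
* **(L2)** Each $\ell_i$ is nonnegative on $\Pi$ and on $Q_0\cap\{\omega=0\}$. Moreover $\Delta_i:=\ell_i\cdot a_{\tau(i)}>0$.
* **(L3)** Suppose $\ell_i\cdot z\ge0$ for all $i$, and $\min(\ell_i\cdot z,\ell_j\cdot z)=0$ whenever $\ell_i\cdot\ell_j=0$. Then $z\in\mathcal K$.

(L1) is immediate. For (L2), note that $r-\omega'\cdot\omega\ge2$ when $\omega=0$ or $\omega$ is a sign vector other than $\omega'$.

For (L3), let $z\neq0$. Vectors of different types are orthogonal, so by (L1) $z$ lies in a single $H_\tau$ and $a_\tau\cdot z>0$. Rescale so that $a_\tau\cdot z=1$. Then $z\in Q_\tau$, which settles the case $\tau\ne0$. If $\tau=0$, the vectors representing $1+\omega_l$ and $1-\omega_l$ are orthogonal, so $\omega\in\{\pm1\}^r$. The inequalities with $\omega'=\omega$ then give $z\in\Pi_0$.

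Let $L$ be the matrix with columns $\ell_i$, and let $\Delta=\operatorname{diag}(\Delta_i)$. Define
$$Y(s)=s\Delta-s^2L^{\mathsf T}(s+T)^{-1}L,\qquad W(s,t)=Y(s^2)/s.\tag{4}$$
From now on $t=2^{-\nu}$.

**Lemma 7.** Statement 3 of Theorem 1 holds.

*Proof.* Put a standard measure on $\Pi_0$, and its marginals on the $\Pi_j$. Then the inner product of $H_\tau$ is the $L^2$ inner product on $\Pi_\tau$.

On $\Pi$ the $\ell_i$ are nonnegative and sum to 1. Jensen's inequality therefore gives $|Lb|^2\le b\cdot\Delta b$. So
$$W=s(\Delta-L^{\mathsf T}L)+L^{\mathsf T}sT(s^2+T)^{-1}L$$
is a sum of positive semidefinite matrices multiplied by $s$ or by $s/(s^2+\lambda)$ with $\lambda>0$. Hence it is lossless and positive-real.

By (3), $N$ maps a point of any $Q_\tau$ to a sum of three points of $Q_1\cup Q_2\cup Q_3\cup(Q_0\cap\{\omega=0\})$. With (L2), this shows that $N^m\ell_j\ge0$ on $\Pi$ for all $m\ge0$. Hence $\ell_i\cdot N^m\ell_j\ge0$. Also $3^{-m}\ell_i\cdot N^m\ell_j\to\Delta_i\Delta_j/4>0$. Since $(s+T)^{-1}=\sum_mN^m/(s+4)^{m+1}$, the off-diagonal entries of $Y(s)$ are negative.

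Finally, $L\mathbf 1=\sum_\tau a_\tau$ is fixed by $T$. So $Y(s)\mathbf 1=\frac{s}{s+1}\Delta\mathbf 1$, which is positive. ∎

**Proposition 8.** If $\nu\in A$, then $Y$ is the admittance of an RC network. If $\nu\notin B$, then $Y$ is a limit of such admittances.

*Proof.* Take the measure of Lemma 6(3) on $\Pi_0$, and its marginals on the $\Pi_j$. The interior nodes are the atoms $z$ of these four measures, with masses $m(z)$. Insert the following elements.

* Join $z=(1,\omega,X_1,X_2,X_3)$ to each $(1,X_j)_j$ by a conductance $m(z)$.
* Join $(1,X)_1,(1,X)_2,(1,X)_3$ in pairs by conductances equal to their common mass.
* Join every node $z$ to terminal $0$ by a conductance $m(z)$.
* Join every node $z$ to terminal $i$ by a capacitance $m(z)\,\ell_i\cdot z$, omitted if it is zero.

Give the terminals the voltages $b$ and the interior nodes the potential $f\cdot z$, where $f\in H$. By (3) and the conditional expectations in the definition of "standard", the current leaving $z$ through resistors is $m(z)\,Tf\cdot z$. The current leaving through capacitors is $s\,m(z)(f-Lb)\cdot z$.

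So Kirchhoff's current law holds when $f=s(s+T)^{-1}Lb$. By orthonormality, the current entering at terminal $i$ is
$$s\sum_zm(z)(\ell_i\cdot z)(b_i-f\cdot z)=s(\Delta_ib_i-\ell_i\cdot f)=(Y(s)b)_i.$$
If $\nu\in A$, the network is finite and we are done.

In general the network is countable, with finite total conductance and capacitance. The potential above is bounded. So it minimizes the energy among bounded functions with boundary values $b$, and the minimum is $b\cdot Y(s)b$.

Now identify all but the first $k$ interior nodes with terminal $0$, and merge parallel elements. The resulting finite network has minimum energy at least $b\cdot Y(s)b$. Its minimum energy is at most that of the truncated potential, which tends to $b\cdot Y(s)b$ by dominated convergence. ∎

## 5. Every realization contains the computation

**Proposition 9.** Suppose a sequence of grounded RC networks has admittances $Y_k\to Y$ on $(0,\infty)$. Then $\Omega_t$ carries a balanced measure. If one finite RC network has admittance $Y$, then $\Omega_t$ carries a finitely supported balanced measure.

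We usually suppress $k$. Put $\|f\|^2=G(f)+C(f)$, and write $f\approx g$ if $\|f-g\|\to0$.

### Step 1. The admittance determines the energies

On $\mathbb R^n\oplus H$ define quadratic forms
$$G_*(b,f)=f\cdot Tf,\qquad C_*(b,f)=b\cdot\Delta b-2f\cdot Lb+|f|^2,$$
and put $h_*(s)b=(b,\ s(s+T)^{-1}Lb)$. Expanding gives the analogue of (1):
$$(G_*+sC_*)\big(h_*(s)b,(b',f')\big)=b'\cdot Y(s)b.$$

We claim that $G(h_i(s),h_j(s'))$ and $C(h_i(s),h_j(s'))$ converge to their starred counterparts.

For $s\ne s'$, applying (1) at $s$ and at $s'$ gives two linear equations. They determine both numbers from $Y_k(s)$ and $Y_k(s')$, and the starred quantities satisfy the same equations with $Y$.

For $s=s'$, the function $b\cdot Y_k(s)b=\min_f(G+sC)(f)$ is concave in $s$, with supergradient $C(h(s)b)$. These supergradients converge to the derivative of the smooth limit $b\cdot Y(s)b$, which is $C_*(h_*(s)b)$. Polarization and (1) finish the claim.

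The vectors $h_*(s)e_i$ span $\mathbb R^n\oplus H$, since $h_*(s)b$ tends to $(b,0)$ as $s\to0$ and to $(b,Lb)$ as $s\to\infty$. Choose a basis among them. Let $\Phi=\Phi_k:\mathbb R^n\oplus H\to\mathbb R^V$ be the linear map sending each basis vector $h_*(s)e_i$ to $h_i(s)$. Then $\Phi(b,f)$ has boundary values $b$, and
$$G\circ\Phi\to G_*,\qquad C\circ\Phi\to C_*,\qquad\Phi h_*(s)b\approx h(s)b\ \text{ for all }s>0,\ b.\tag{5}$$
For the last assertion, the difference is a fixed linear combination of functions $h_j(s')$, and the corresponding starred combination is zero.

### Step 2. Twins give nonnegative superharmonic functions

Fix $s$ and twins $i,i'$, and put $w=h_i(s)-h_{i'}(s)$. By (5), $w\approx\Phi(e_i-e_{i'},0)$. So $G(w^\pm)\to0$ and $C(w)\to2\Delta_i$.

The functions $w^+$ and $w^-$ have boundary values $e_i$ and $e_{i'}$. For each $\eta>0$,
$$G(w^-)+\eta C(w^-)\ge Y_{k,i'i'}(\eta)\to\eta\Delta_i+O(\eta^2).$$
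Thus $\liminf C(w^-)\ge\Delta_i$. Since $C(w^+)+C(w^-)\le C(w)$, we get $\limsup C(w^+)\le\Delta_i$.

For $\eta\le1$, equation (1) gives
$$\eta\|w^+-h_i(\eta)\|^2\le(G+\eta C)(w^+-h_i(\eta))=(G+\eta C)(w^+)-Y_{k,ii}(\eta).$$
The right side has limit superior $O(\eta^2)$. Also $\limsup\|h_i(\eta)-\Phi(e_i,0)\|=O(\eta)$ by (5). Letting $\eta\to0$ shows that $w^+\approx\Phi(e_i,0)$. Therefore
$$\min(h_i(s),h_{i'}(s))=h_i(s)-w^+\approx\Phi\big(0,\ s(s+T)^{-1}\ell_i\big).$$

By a diagonal argument we can choose $s_k\to\infty$ so slowly that, for all $i$,
$$u_i:=\min(h_i(s_k),h_{i'}(s_k))\approx\Phi(0,\ell_i).$$
Each $u_i$ is nonnegative and vanishes at every terminal.

Put $C'=C+G/s_k$. On sequences of bounded norm, $C'$ and $C$ differ by $o(1)$. A minimum of harmonic functions is superharmonic, so
$$C'(g,u_i)\ge0\quad\text{for every }g\ge0\text{ vanishing at the terminals}.\tag{6}$$
The same holds with $v=\min(u_i,u_j)$ in place of $u_i$. Consequently $C'(v)\le C'(u_i,v)\le C'(u_i,u_j)$, and the last term tends to $\ell_i\cdot\ell_j$. In particular,
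$$C'(\min(u_i,u_j))\to0\quad\text{whenever }\ell_i\cdot\ell_j=0.\tag{7}$$

### Step 3. Limiting measures

Define $\mathbf z=(LL^{\mathsf T})^{-1}Lu:V\to H$. It vanishes at the terminals, and $f\cdot\mathbf z\approx\Phi(0,f)$ for all $f\in H$. In particular $\ell_i\cdot\mathbf z\approx u_i$.

From now on, take limits along a fixed free ultrafilter, so that every bounded sequence converges. For $f\in H$ and a Lipschitz function $\varphi:H\to\mathbb R$ with $\varphi(0)=0$, put
$$[\varphi,f]=\lim C(\varphi(\mathbf z),f\cdot\mathbf z).$$

**Lemma 10.** This bilinear pairing has the following properties.

1. $[f',f]=f'\cdot f$ for $f'\in H$.
2. $\lim G(\varphi(\mathbf z),f\cdot\mathbf z)=[\varphi,Tf]$.
3. If $\varphi\ge0$ on $\mathcal K$, then $[\varphi,\ell_i]\ge0$ for every $i$.

*Proof.* Part 1 follows from (5).

For part 2, define linear functionals on $\mathbb R^n\oplus H$ by $\mathfrak g=\lim G(\varphi(\mathbf z),\Phi\,\cdot)$ and $\mathfrak c=\lim C(\varphi(\mathbf z),\Phi\,\cdot)$. Since $\varphi(\mathbf z)$ vanishes at the terminals, (1) and (5) give $(\mathfrak g+s\mathfrak c)(h_*(s)b)=0$ for all $s>0$. At infinity,
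$$h_*(s)b=(b,Lb)-s^{-1}(0,TLb)+O(s^{-2}).$$
Comparing constant terms gives $\mathfrak g(b,Lb)=\mathfrak c(0,TLb)$. Moreover $\mathfrak g(b,0)=0$, because $G_*(b,0)=0$. As $L$ is onto, part 2 follows.

For part 3, define for $u\in[0,\infty)^n$
$$z(u)=(LL^{\mathsf T})^{-1}Lu,\qquad\rho(u)=\sum_j|u_j-\ell_j\cdot z(u)|+\sum_{\ell_j\cdot\ell_l=0}\min(u_j,u_l).$$
By (L3), $\rho(u)=0$ implies $z(u)\in\mathcal K$. By compactness of the simplex and homogeneity, for each $\delta>0$ there is $M_\delta$ with
$$\operatorname{dist}(z(u),\mathcal K)\le\delta\sum_ju_j+M_\delta\,\rho(u).$$
So the function
$$\varphi(\mathbf z)+\operatorname{Lip}(\varphi)\Big(\delta\sum_ju_j+M_\delta\,\rho(u)\Big)$$
is nonnegative on $V$ and vanishes at the terminals. Apply (6) to it. We have $C'(\rho(u))\to0$, by (7) and $u_j\approx\ell_j\cdot\mathbf z$. Hence $[\varphi,\ell_i]\ge-O(\delta)$, and we let $\delta\to0$. ∎

The $\ell_i$ span $H$, so part 3 shows that $[\varphi,f]$ depends only on $\varphi|_{\mathcal K}$. By Lipschitz extension, the pairing is defined for all Lipschitz functions on $\mathcal K$ that vanish at $0$.

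Let $\psi$ be a Lipschitz function on $\Pi_\tau$. Define $\hat\psi(\lambda p)=\lambda\psi(p)$ for $p\in\Pi_\tau$ and $\lambda\ge0$, and put $\hat\psi=0$ on the other three cones. Then $\hat\psi$ is Lipschitz on $\mathcal K$, because $\Pi_\tau$ is compact and the four cones lie in orthogonal subspaces.

By (L1) and Lemma 10, the functional $\psi\mapsto[\hat\psi,a_\sigma]$ is positive and has total mass $a_\tau\cdot a_\sigma$. By the Riesz representation theorem, there is a probability measure $m_\tau$ on $\Pi_\tau$ with
$$[\hat\psi,a_\tau]=\int\psi\,dm_\tau,\qquad[\hat\psi,a_\sigma]=0\quad(\sigma\ne\tau).\tag{8}$$

### Step 4. The measure $m_0$ is balanced

**Lemma 11.** Let $\Theta:\mathcal K\to H$ be Lipschitz with $\Theta(0)=0$. Suppose it is monotone, meaning that $(\Theta z-\Theta z')\cdot(z-z')\ge0$ for all $z,z'\in\mathcal K$. Then, summing over the standard basis of $H$,
$$\sum_e[e\cdot\Theta,\ e]\ge0,\qquad\sum_e[e\cdot\Theta,\ Te]\ge0.$$

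*Proof.* Fix $\delta>0$. For small $\lambda>0$, the map $I-\lambda(\Theta+\delta I)$ is 1-Lipschitz on $\mathcal K$. By Kirszbraun's theorem it has a 1-Lipschitz extension $J:H\to H$. Then $\tilde\Theta=(I-J)/\lambda$ is Lipschitz and monotone on all of $H$, and it extends $\Theta+\delta I$.

The sum $\sum_eC(e\cdot\tilde\Theta(\mathbf z),e\cdot\mathbf z)$ is a nonnegative combination of the numbers
$$\big(\tilde\Theta\mathbf z(v)-\tilde\Theta\mathbf z(v')\big)\cdot\big(\mathbf z(v)-\mathbf z(v')\big)\ge0.$$
The same is true with $G$ in place of $C$. Take limits, using Lemma 10(2) for $G$, and let $\delta\to0$. ∎

We apply Lemma 11 to two maps.

*Second moments.* Let $x\ne a_\tau$ be a basis vector of $H_\tau$, and let $\psi(p)=(x\cdot p)^2$ on $\Pi_\tau$. Take
$$\Theta z=(x\cdot z)\,x-\hat\psi(z)\,a_\tau.$$
For $z=\lambda p$ and $z'=\lambda'p'$ with $p,p'\in\Pi_\tau$,
$$(\Theta z-\Theta z')\cdot(z-z')=\lambda\lambda'(x\cdot p-x\cdot p')^2.$$
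For all other pairs in $\mathcal K$ this product is $0$. The first inequality of Lemma 11 gives
$$\int(x\cdot p)^2\,dm_\tau(p)\le1.\tag{9}$$

*Couplings.* Let $\tau\ne\sigma$. Besides the edge $a_\tau a_\sigma$, the graph of $N$ matches $d$ basis vectors $x_q\in H_\tau$ with $d$ basis vectors $x'_q\in H_\sigma$. Let $X,X'\in\mathbb R^d$ be the corresponding coordinates on $\Pi_\tau$ and $\Pi_\sigma$.

For a 1-Lipschitz function $\psi:\mathbb R^d\to\mathbb R$ and $\theta\in\mathbb R$, define functions on $\Pi_\tau$ and $\Pi_\sigma$ by
$$\alpha=\tfrac12|X|^2+\theta\psi(X),\qquad\beta=\tfrac12|X'|^2-\theta\psi(X')+\tfrac12\theta^2.$$
Then $\alpha+\beta-X\cdot X'\ge\frac12(|X-X'|-|\theta|)^2\ge0$. Take
$$\Theta z=\sum_q(x_q\cdot z)\,x'_q-\hat\alpha(z)\,a_\sigma-\hat\beta(z)\,a_\tau.$$
For $z=\lambda p$ with $p\in\Pi_\tau$, and $z'=\lambda'p'$ with $p'\in\Pi_\sigma$,
$$(\Theta z-\Theta z')\cdot(z-z')=\lambda\lambda'(\alpha+\beta-X\cdot X')\ge0.$$
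For every other unordered pair of types the product is $0$, by orthogonality.

We have $x_q\cdot Tx'_q=-1$ and $Ta_\sigma=4a_\sigma-\sum_{\sigma'\ne\sigma}a_{\sigma'}$. So the second inequality of Lemma 11, together with (8), reads
$$-d+\int\alpha\,dm_\tau+\int\beta\,dm_\sigma\ge0.$$
By (9), it follows that for every real $\theta$,
$$\theta\Big(\int\psi(X)\,dm_\tau-\int\psi(X')\,dm_\sigma\Big)+\tfrac12\theta^2\ge0.$$
Hence the two integrals are equal. As $\psi$ was arbitrary, $X$ and $X'$ have the same law.

The pairs $(0,j)$ show that the law of $X_j$ under $m_0$ is $m_j$. The pairs $(j,l)$ show that $m_1,m_2,m_3$ agree. So $m_0$ is a balanced measure on $\Pi_0\cong\Omega_t$.

### Step 5. Finite networks give finite support

Suppose that every network in the sequence is the same one, with node set $V$. Suppose also that the support of $m_0$ has more than $|V|$ points. Choose nonnegative Lipschitz functions $\psi_0,\dots,\psi_{|V|}$ on $\Pi_0$ with disjoint supports and positive integrals.

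Extend each $\hat\psi_j$ to a nonnegative Lipschitz function $\varphi_j$ on $H$. Replace $\varphi_j$ by $(\varphi_j-\sum_{l\ne j}\varphi_l)^+$. This changes nothing on $\mathcal K$, and now no two of the functions are positive at the same point.

Every $[\varphi_j,a_0]$ is positive. So for some $k$, none of the functions $\varphi_j(\mathbf z)$ vanishes identically on $V$. This requires $|V|+1$ nodes, a contradiction. Proposition 9 is proved. ∎

**Proof of Theorem 1.** Take $W$ from (4). Statement 3 is Lemma 7. Proposition 8 and the RC–LC correspondence give the "if" parts of statements 1 and 2.

Conversely, suppose $W_\nu$ is approximable. By Lemma 5 it is a limit of LC admittances, so $Y$ is a limit of RC admittances. Proposition 9 and Lemma 6 give $\nu\notin B$.

If $W_\nu$ is realizable, apply Lemma 5 to a constant sequence. This shows that one finite RC network has admittance $Y$. Proposition 9 and Lemma 6 then give $\nu\in A$. ∎

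## 6. Arbitrary ports: proof of Theorem 2

We add ports that force a common ground. Let $Z=W_\nu^{-1}$. By Lemma 7, $W_\nu(1)$ is the admittance of a complete graph of resistors on $\{0,\dots,n\}$. The strict maximum principle gives
$$0<Z_{ij}(1)<Z_{ii}(1)\qquad(i\ne j).$$

Take $p=n+\binom n2$ ports, labelled $i$ and $ij$ with $i<j$. Define a symmetric matrix $\tilde Z$ by
$$J\cdot\tilde ZJ=I\cdot ZI+s\sum_{i<j}J_{ij}^2,\qquad I=\sum_iJ_ie_i+\sum_{i<j}J_{ij}(e_i-e_j).$$
It is positive definite for $s>0$. It suffices to show that $\tilde Z$ is realizable, or approximable, by general $p$-ports exactly when $W_\nu$ is so by grounded $n$-ports.

Given a grounded network, use $(i,0)$ as port $i$. For port $ij$, attach a new node to $i$ by a unit inductor, and use that node together with $j$. This proves one direction.

Conversely, take general $p$-ports whose impedances tend to $\tilde Z$. In the exact case use a constant sequence. Work at $s=1$, and let $\mathcal R$ denote effective resistance. Fix $i<j$, and let ports $i$ and $j$ be the (head, tail) pairs $(x,a)$ and $(y,b)$. We claim that
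$$\min\big(\mathcal R(x,y),\mathcal R(a,b)\big)\to0.\tag{10}$$

The ports $i$, $j$ and $ij$ eventually lie in one component, because their limiting mutual impedances are nonzero. Let $\phi$ be the potential produced by current $1$ in port $i$ and current $-1$ in port $j$. Then
$$\phi(x)-\phi(a)\to v_1=Z_{ii}-Z_{ij}>0,\qquad\phi(b)-\phi(y)\to v_2=Z_{jj}-Z_{ij}>0.$$
The voltage across port $ij$ tends to $v_1+v_2$.

On this component, $\phi$ attains its maximum at $x$ or $b$, and its minimum at $a$ or $y$. Hence either $\phi(x)-\phi(y)$ or $\phi(b)-\phi(a)$ is at least $v_1+v_2-o(1)$. Reversing all ports exchanges the two cases. So consider a subsequence on which the first holds. On it, $\phi(b)-\phi(a)\le o(1)$.

Let $g$ be the Green function grounded at $a$, and put $R=g(b,b)=\mathcal R(a,b)$. Then
$$\phi(b)-\phi(a)=g(b,x)+\big(R-g(b,y)\big).$$
Both terms are nonnegative, so both tend to $0$. Since $g(x,y)-g(x,b)\to Z_{ij}$, we get $g(x,y)\to Z_{ij}>0$. Also $g(y,y)\le R+\mathcal R(b,y)=R+O(1)$.

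The function $g(\cdot,b)g(y,y)-g(\cdot,y)g(y,b)$ vanishes at $a$ and $y$ and is superharmonic elsewhere. So it is nonnegative. Evaluating it at $x$ gives
$$(Z_{ij}+o(1))(R-o(1))\le o(1)\,(R+O(1)).$$
Thus $R\to0$, which proves (10).

Call two nodes *close* if their effective resistance tends to $0$. This is an equivalence relation. After passing to a subsequence, any two of the first $n$ ports have close heads or close tails.

Suppose two of these ports have tails that are not close. Then their heads are close. The tail of any third port fails to be close to one of those two tails, so its head is close to both heads. Hence all heads are close or all tails are close. After reversing all ports if necessary, all tails are close.

Now move the tail of each of these ports to the tail of port 1. The impedance matrix is the Gram matrix of the unit current injections of the ports, in the norm dual to $E_s$. Each injection changes by a vector whose norm tends to $0$, for every $s>0$. So the new $n\times n$ impedances still tend to $Z$.

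They are eventually nonsingular, so the common tail and the $n$ heads are distinct. After discarding the other components, we have grounded $n$-ports whose admittances tend to $W_\nu$. In the exact case the sequence is constant, so its admittance equals $W_\nu$. ∎

## 7. Synthesis to a tolerance: proof of Theorem 3

We embed the network in a cube by its potentials, smooth it, and redraw it on a grid. In this section $|\cdot|$ is the $\ell^1$ norm and all implied constants are absolute.

Define $z:V\to[0,1]^D$ by $z=(h_i(s))_{i\le n,\,s\in S}$. Distinct terminals are at sup-distance 1. For an edge $e=vw$ put $d_e=z(w)-z(v)$, and ignore edges with $d_e=0$. Comparing energies at different frequencies gives
$$\Lambda:=\max_{s\in S}\sum_ey_e(s)|d_e|^2\le D^2\kappa^3\operatorname{tr}Y(1).$$

Let $1/\eta$ be an integer at least $8n$. Put $\lambda=\eta^3$, $\delta=\eta^5/D$ and $\Gamma=\delta\mathbb Z^D$.

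Let $\vartheta\ge0$ be the cubic B-spline, a $C^2$ function supported on $[-2,2]$. The sums of $\vartheta$, $|\vartheta'|$ and $|\vartheta''|$ over any translate of $\mathbb Z$ are $1$, at most $2$, and at most $4$. Put $\rho(x)=\prod_j(\delta/\eta)\vartheta(x_j/\eta)$. Since $\eta/\delta$ is an integer, summing over any translate of $\Gamma$ gives
$$\sum\rho=1,\qquad\sum|\partial_j\rho|\le2/\eta,\qquad\sum|\partial_j\partial_l\rho|\le4/\eta^2.\tag{11}$$

**The new network.** For each edge $e=vw$, put $u_e=d_e/|d_e|$. Choose $u'_e$ with $\lambda u'_e\in\Gamma$ and $|u'_e-u_e|\le\eta^2$. Put
$$\rho_e(x)=\int_0^1\rho(x-z(v)-\theta d_e)\,d\theta.$$
Join each $x\in\Gamma$ to $x+\lambda u'_e$ by the admittance $y_e(s)\,|d_e|^2\lambda^{-2}\rho_e(x)$.

Identify all grid points within sup-distance $2\eta$ of $z(j)$ to form terminal $j$. Discard components that contain no terminal. All remaining nodes lie in $[-1,2]^D$, so there are at most $(3/\delta+1)^D$ of them.

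**Comparison of energies.** Fix $s\in S$ and $b\in\{0,1\}^n$, and put $b_0=0$. Let $E'$ be the energy on $\Gamma$ before the identifications. Let $f(x)=\sum_ib_ix_{i,s}$, so that $f\circ z=h(s)b$. Then
$$E'(f)=\sum_ey_e(s)|d_e|^2f(u'_e)^2=b\cdot Y(s)b+O(\eta^2\Lambda).\tag{12}$$

Let $g:\Gamma\to[0,1]$ equal $b_j$ on the points that form terminal $j$, for each $j$. Put $\bar g(v)=\sum_xg(x)\rho(x-z(v))$. This function on $V$ has boundary values $b$. Summation by parts gives
$$E'(f,g)=\sum_ey_e(s)|d_e|^2f(u'_e)\sum_xg(x)\,\frac{\rho_e(x-\lambda u'_e)-\rho_e(x)}{\lambda}.$$

By (11) and Taylor's formula, the difference quotient equals $-u_e\cdot\nabla\rho_e$ up to an error $O(\eta)$ in $\ell^1(\Gamma)$. Replacing $f(u'_e)$ by $f(u_e)$ then costs $O(\eta^2\cdot\eta^{-1}\Lambda)$. Also
$$-d_e\cdot\nabla\rho_e(x)=\rho(x-z(w))-\rho(x-z(v)).$$
Therefore, by (1),
$$E'(f,g)=E_s(h(s)b,\bar g)+O(\eta\Lambda)=b\cdot Y(s)b+O(\eta\Lambda).\tag{13}$$

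Take $g$ to be the minimizer in the new network, extended by $0$ to the discarded points. By (12) and (13),
$$b\cdot Y'(s)b=E'(g)\ge2E'(f,g)-E'(f)\ge b\cdot Y(s)b-O(\eta\Lambda).$$

For the reverse bound, note that $|f-b_j|\le2n\eta$ on the points forming terminal $j$. So the truncation of $(f-2n\eta)/(1-4n\eta)$ to $[0,1]$ has boundary values $b$. Hence
$$b\cdot Y'(s)b\le(1-4n\eta)^{-2}E'(f)\le b\cdot Y(s)b+O(n\eta\Lambda).$$

Taking $b=e_i$ and $b=e_i+e_j$ shows that every entry of $Y'(s)-Y(s)$ is $O(\eta D^3\kappa^3\operatorname{tr}Y(1))$. Choose $\eta$ of order $\varepsilon/(D\kappa)^3$. ∎

## 8. Proof of Corollary 4

For a fixed number of nodes, realizability of a given matrix is a first-order sentence about real numbers, so it is decidable. Hence realizability is in $\Sigma^0_1$.

Let $W$ have no poles on $(0,\infty)$, which is a decidable condition and is necessary for approximability. For a finite nonempty set $S\subset\mathbb Q_{>0}$, put
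$$\operatorname{dist}_S(W)=\inf_{Y\text{ realizable}}\ \max_{s\in S,\ i,j}|W_{ij}(s)-Y_{ij}(s)|.$$
Only networks that do at least as well as the empty network matter, and for these $\operatorname{tr}Y(1)$ has a computable bound. By Theorem 3, restricting to a computable number of nodes changes the infimum by as little as we wish. Tarski's procedure computes the restricted infimum to any precision. This proves the last sentence of the corollary.

Every admittance satisfies $Y(s)\le\max(s/s',s'/s)Y(s')$. So convergence to $W$ at the positive rationals implies convergence on $(0,\infty)$. Thus $W$ is approximable exactly when $\operatorname{dist}_S(W)=0$ for all such $S$. This is a $\Pi^0_1$ condition.

Now let $A$ and $B$ be the sets of programs that halt on their own code with output $0$ and with output $1$. Each is $\Sigma^0_1$-complete, and no recursive set separates them. Theorem 1 gives (a) and (b). A computable bound on size would make realizability decidable, which gives (c).

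For (d), take the real span of the three coefficients of $W(s,t)$ as a polynomial in $t$. Given a definable subset of this span, the set of $t$ for which $W(\cdot,t)$ belongs to it is a finite union of points and intervals. It therefore contains $2^{-\nu}$ for all large $\nu$, or for no large $\nu$. But it must contain $2^{-\nu}$ for $\nu\in A$ and omit it for $\nu\in B$, and both sets are infinite. ∎

## 9. Remarks

**Other element sets.** Propositions 8 and 9 prove statements 1 and 2 of Theorem 1 within the class of RC networks, with $Y$ in place of $W$. Substituting $1/s$ for $s$ gives the RL case. By Bott–Duffin, Theorem 1 is unchanged if every rational positive-real two-terminal element is allowed.

**The black box functor.** The behaviour of a circuit with terminals $0,\dots,n$ determines its admittance matrix, and is determined by it. So membership in the image of the black box functor of [2, 8], restricted to RLC circuits, is undecidable within a single hom-set.

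**What remains open.** The number of ports in our construction is large, and we have not tried to reduce it. One port is decidable by Bott–Duffin. We do not settle the case of two ports, which includes the classical three-terminal RC problem.
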